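\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rdeg}{rdeg}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}

\title[Almost sure dynamical Mordell--Lang]{An Almost Sure Dynamical Mordell--Lang Theorem for Groups of Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated group of automorphisms of a complex
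quasi-projective variety. We prove that, almost surely, all but finitely
many visits of a random orbit to a subvariety are accounted for by a
virtually solvable quotient of $\Gamma$. For any finitely supported step
distribution, the probability of a visit at time $n$ is periodic up to an
error of the optimal order $n^{-1/2}$. Along a Zariski dense orbit of a
group with property~(T), this probability decays exponentially.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{return set} of a point $x$ to a subvariety $V$ under a map $f$
is $\{n\ge0:f^n(x)\in V\}$. In characteristic zero, the dynamical
Mordell--Lang conjecture predicts that this set is eventually periodic.
J.~Bell \cite{Bell} proves this for automorphisms of affine varieties,
and Bell, D.~Ghioca, and T.~Tucker \cite{BGT} prove it for all \'etale
maps.

Ghioca, Tucker, and M.~Zieve \cite[Question~1.5]{GTZ} raise the problem
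for several commuting maps and show that the direct analogue fails. By
T.~Scanlon--Y.~Yasufuku \cite{SY}, the return sets can then be arbitrary
solution sets of exponential-polynomial equations; see also
\cite[Section~7]{Survey}. Noncommutativity does not remove the difficulty.
For $\operatorname{SL}_m(\Z)\ltimes\Z^m$ acting on affine space, to
describe all returns of the origin is to describe all integer points of
$V$. We solve the almost sure form of the problem, for every finitely
generated group of automorphisms in every dimension, by reducing it to a
virtually solvable quotient.

In what follows, $X$ is a complex quasi-projective variety, $x\in X$, and
$\mu$ is a finitely supported probability measure on $\Aut(X)$ whose
support generates the group $\Gamma$. We call $\mu$ \emph{admissible} if
its support generates $\Gamma$ as a semigroup. Symmetric measures are
admissible. For independent $f_1,f_2,\ldots$ with law $\mu$, put
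\[
g_n=f_n\cdots f_1,\qquad x_n=g_nx.
\]
Subvarieties are closed and may be reducible.

\begin{theorem}\label{thm:main}
Let $\mu$ be admissible. There is a normal subgroup $\Delta$ of $\Gamma$,
with $\Gamma/\Delta$ virtually solvable, such that for every subvariety
$V\subset X$ and every $A>0$,
\[
\Prob\bigl(x_n\in V\text{ and }\Delta x_n\not\subset V\bigr)\ll n^{-A}.
\]
In particular, almost surely, for all sufficiently large $n$,
\[
x_n\in V\quad\Longleftrightarrow\quad \Delta x_n\subset V.
\]
\end{theorem}

The condition on the right depends only on the image of $g_n$ in
$\Gamma/\Delta$. For a fixed projective embedding of $X$, the implied
constant depends on $V$ only through the degrees of its defining
equations. A solvable quotient has to appear, since the simple random
walk on $\Z\subset\C$ returns to $0$ infinitely often. When $\Delta x$ is
Zariski dense, the quotient contributes nothing.

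\begin{corollary}\label{cor:generic}
Let $\mu$ be admissible, let $X$ be irreducible, and let $\Gamma x$ be
Zariski dense. Assume one of the following.
\begin{enumerate}[label=(\roman*)]
\item No subgroup of finite index in $\Gamma$ maps onto $\Z$.
\item $X$ is a surface, and $\Gamma$ contains a nonabelian free group
whose nontrivial elements preserve no rational fibration by curves.
\end{enumerate}
Then $\Prob(x_n\in V)\ll n^{-A}$ for every $V\ne X$ and every $A>0$.
Almost surely, every infinite subsequence of $(x_n)$ is Zariski dense.
\end{corollary}

A surface automorphism of dynamical degree greater than one preserves no
fibration. Thus (ii) covers the non-elementary groups of automorphisms of
projective surfaces studied by S.~Cantat--R.~Dujardin \cite{CD}.

For random walks on semisimple linear groups, exponential escape from
subvarieties is known by work of R.~Aoun \cite{Aoun} and
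A.~Lubotzky--C.~Meiri \cite{LM}. O.~Becker--E.~Breuillard \cite{BB} make
the rate uniform in the walk. In that setting all translates of $V$ have
bounded degree, whereas here the degrees may grow exponentially. We know
of no earlier rate of escape for general nonlinear actions.

Our second result needs no assumption on $\mu$.

\begin{theorem}\label{thm:periodic}
For every subvariety $V\subset X$, there is a periodic sequence $(\pi_n)$
such that
\[
\bigl|\Prob(x_n\in V)-\pi_n\bigr|\ll n^{-1/2}.
\]
If $\mu$ is admissible, $X$ is irreducible, $\Gamma x$ is Zariski dense,
and $V\ne X$, then $\pi_n=0$.
\end{theorem}

When $\mu$ is a point mass, the probabilities are $0$ or $1$, and the
first assertion is the dynamical Mordell--Lang theorem for one
automorphism. The walk on $\Z$ shows that the exponent $1/2$ is optimal.
Theorem~\ref{thm:periodic} may also be read as a nonlinear
Littlewood--Offord inequality. Compare P.~Tiep--V.~Vu \cite{TV} for
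products of matrices and J.~Fox--M.~Kwan--H.~Spink \cite{FKS} for sums of
vectors, where the steps need not be identically distributed.

\begin{theorem}\label{thm:kazhdan}
Suppose that $\Gamma$ has property~\textup{(T)}, $\mu$ is admissible, $X$
is irreducible, and $\Gamma x$ is Zariski dense. Fix a projective
embedding of $X$. There are $C,c>0$ such that every subvariety $V\ne X$
satisfies
\[
\Prob(x_n\in V)\le C\deg(V)\,e^{-cn}.
\]
\end{theorem}

Here $\deg(V)$ is the sum of the degrees of the components of $V$.

The first two theorems are proved $p$-adically. A subgroup of finite index
in $\Gamma$ consists of time-one maps of analytic vector fields on a union
of polydiscs. The orbits of a normal subgroup $N$ have a common $p$-adic
dimension $k$. Apart from pieces contained in $V$, such an orbit meets $V$
in $\ll p^{(k-1)r}$ balls of radius $p^{-r}$. It therefore suffices to
show that the walk gives mass $\ll p^{-kr}$ to each ball. Powers of
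elements of $N$ achieve this after about $p^{2r}$ steps, which gives the
exponent $1/2$. Far down the derived series, the dimension $k$ stabilizes.
We can then use $M$-fold commutators of much smaller powers, and about
$p^{2r/M}$ steps suffice for any fixed $M$.

Section~\ref{sec:prelim} sets up the $p$-adic model. The balls meeting $V$
are counted in Section~\ref{sec:orbits}, and their mass is bounded in
Section~\ref{sec:escape}. Section~\ref{sec:returns} deduces
Theorems~\ref{thm:main} and~\ref{thm:periodic} and
Corollary~\ref{cor:generic}. Section~\ref{sec:kazhdan} proves
Theorem~\ref{thm:kazhdan} by a separate induction on dimension.

\section{Preliminaries}\label{sec:prelim}

We first record a consequence of admissibility.

\begin{lemma}\label{lem:admissible}
If $\mu$ is admissible, there is a normal subgroup $\Gamma'$ of finite
index in $\Gamma$ such that each finite subset of $\Gamma'$ lies in
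$\supp\mu^{*L}$ for some $L\ge1$.
\end{lemma}

\begin{proof}
Choose $q\ge1$ with $\mu^{*q}(1)>0$. The sets $\supp\mu^{*qj}$ increase
with $j$, and their union $H$ is a semigroup. For $g\in H$, write $g^{-1}$
as a positive word in $\supp\mu$. The expression
$g^{-1}=(g^{-1})^qg^{q-1}$ shows that $g^{-1}\in H$. Every positive word
is a word of length less than $q$ times an element of $H$, so $H$ has
finite index. Take for $\Gamma'$ its normal core.
\end{proof}

The following model is standard; see \cite{BGT}, and Cantat--J.~Xie
\cite{CX} for groups. Let $X^\circ$ be the smooth locus of the Zariski
closure of $\Gamma x$. It is invariant, contains $\Gamma x$, and has pure
dimension, say $d$. Over a suitable finitely generated ring $R\subset\C$,
the variety $X^\circ$, with its projective embedding, has a smooth model
$\mathcal X$ to which $x$ and the action of $\Gamma$ extend. By
J.~Cassels \cite{Cassels}, we may embed $R$ in $\Z_p$ for some odd prime
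$p$.

The compact space $\Omega=\mathcal X(\Z_p)$ is a finite union of residue
discs. The completed local ring at the corresponding point of
$\mathcal X(\mathbb F_p)$ is $\Z_p[[u_1,\ldots,u_d]]$, and the coordinate
$z=u/p$ identifies the disc with $\Z_p^d$. We use the maximum norm on each
disc and put distinct discs at distance $p$. Balls are closed. An element
of $\Gamma$ maps each disc onto a disc by a series
\begin{equation}\label{eq:series}
z\longmapsto\sum_\alpha c_\alpha z^\alpha,
\qquad c_\alpha\in p^{\max(|\alpha|-1,0)}\Z_p^d .
\end{equation}
These maps and their inverses are $1$-Lipschitz, so $\Gamma$ acts by
isometries. Let $\cO$ be the closure of $\Gamma x$ in $\Omega$. Since the
action is isometric, every orbit in $\cO$ is dense in $\cO$.

Let $\mathcal A$ be the product, over the discs, of the Tate algebras
$\Q_p\langle z\rangle$, with the Gauss norm. Write
$g^*\varphi=\varphi\circ g$. For $a\ge1$, set
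\[
\Gamma_a=\{g\in\Gamma:\|g^*-1\|\le p^{-a}\}.
\]
This is the group of elements that preserve every disc and whose series
are congruent to $z$ modulo $p^a$. It is normal. It has finite index
because the series \eqref{eq:series} have only finitely many reductions
modulo $p^a$.

For $g\in\Gamma_1$, put $\xi_g=\log g^*$, so that $\|\xi_g\|=\|g^*-1\|$.
For $t\in\Z_p$, the operator $\exp(t\xi_g)$ is a limit of powers of $g^*$
and hence an algebra automorphism. Thus $\xi_g$ is a derivation. We regard
a continuous derivation $\xi$ as a vector field, with value
$\xi(y)=(\xi z)(y)\in\Q_p^d$. On each disc, the flow
\[
g^t(z)=\sum_{j\ge0}\frac{t^j}{j!}\,\xi_g^jz\ \in\ \Z_p\langle t,z\rangle^d
\]
interpolates the iterates of $g$, as in Bell \cite{Bell} and B.~Poonen
\cite{Poonen}. A \emph{bracket of length $\ell$} over a subgroup
$H\le\Gamma_1$ is a vector field
\[
[\xi_{h_1},[\xi_{h_2},\ldots,[\xi_{h_{\ell-1}},\xi_{h_\ell}]\ldots]],
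\qquad h_i\in H.
\]
Brackets have norm at most $1$.

The symbol $O(\varepsilon)$ denotes a $p$-adic vector or operator of norm
at most $\varepsilon$, with no implied constant.

\begin{lemma}\label{lem:estimates}
The following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item If $g\in\Gamma_a$ and $y\in\Omega$, then
$gy-y=\xi_g(y)+O(p^{-a}|\xi_g(y)|)$.
\item If finitely many operators $A_i,B_i$ are all of the form
$1+O(\varepsilon)$, where $\varepsilon<1$, then
\[
\prod_iA_i-\prod_iB_i=\sum_i(A_i-B_i)
+O\bigl(\varepsilon\max_i\|A_i-B_i\|\bigr).
\]
\item Let $\xi$ be the bracket formed from $h_1,\ldots,h_\ell\in\Gamma_1$.
For every $j\ge\ell$, there is a word $c$ in the $h_i^{\pm1}$, of length
$\ll_{\ell,p}p^{j/\ell}$, such that
\[
c^*=1+p^j\xi+O\bigl(p^{-j-\lfloor j/\ell\rfloor}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The chain rule gives $|(\xi_g\varphi)(y)|\le|\xi_g(y)|\,\|\varphi\|$.
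Hence $|(\xi_g^jz)(y)|\le p^{-a(j-1)}|\xi_g(y)|$. Since $p$ is odd,
$v_p(j!)\le j-2$ for $j\ge2$, and (i) follows from the series for the
flow. Part~(ii) follows by replacing the factors one at a time.

For (iii), put $m=\lfloor j/\ell\rfloor$ and write $j=j_1+\cdots+j_\ell$
with $j_i\in\{m,m+1\}$. Then
\[
\bigl(h_i^{p^{j_i}}\bigr)^*=1+p^{j_i}\xi_{h_i}+O(p^{-j_i-m}).
\]
Suppose that $A=1+p^u\eta+O(p^{-u-m})$ and $B=1+p^v\eta'+O(p^{-v-m})$,
where $u,v\ge m$ and $\eta,\eta'$ have norm at most $1$. Then
\[
A^{-1}B^{-1}AB=1+A^{-1}B^{-1}[A-1,B-1]
=1+p^{u+v}[\eta,\eta']+O(p^{-u-v-m}).
\]
So we may take for $c$ an iterated commutator of the $h_i^{p^{j_i}}$.
\end{proof}

\section{Orbits of normal subgroups}\label{sec:orbits}

Fix a normal subgroup $N$ of $\Gamma$ contained in $\Gamma_1$. It need not
be finitely generated. For $y\in\cO$, let
\[
\cD_N(y)=\operatorname{span}_{\Q_p}\{\xi_g(y):g\in N\}.
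\]
Since $hg^th^{-1}=(hgh^{-1})^t$, the differential of $h\in\Gamma$ carries
$\cD_N(y)$ onto $\cD_N(hy)$. For each $j$, the set where
$\dim\cD_N(y)\le j$ is therefore closed and invariant, so it is empty or
equal to $\cO$. Thus the dimension is a constant $k=k(N)$.

A tuple of vector fields $(\xi_1,\ldots,\xi_k)$ of norm at most $1$ is a
\emph{$b$-frame at $y$}, where $b\ge0$ is an integer, if
\[
\Bigl|\sum_i\tau_i\xi_i(y)\Bigr|\ge p^{-b}|\tau|
\qquad\text{for all }\tau\in\Q_p^k.
\]
This property persists when $y$ or the fields are changed by
$O(p^{-b-1})$. Suppose that the values of a family of such fields span a
space of dimension at least $k$ at every point of $\cO$. By compactness,
there are $b$ and finitely many $k$-tuples from the family such that one
of them is a $b$-frame at any given point of $\cO$. We call this a
\emph{finite system of $b$-frames}.

Choose such a system from the fields $\xi_g$, $g\in N$, and put
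\[
N^\circ=N\cap\Gamma_{2b+1}.
\]
This group is normal in $\Gamma$ and has finite index in $N$. To a tuple
$(\xi_{h_1},\ldots,\xi_{h_k})$ of the system we attach the map
\[
\Phi(t,y)=h_1^{t_1}\cdots h_k^{t_k}y,\qquad t\in\Z_p^k.
\]
On each disc, its coordinates belong to $\Z_p\langle t,y\rangle$.

\begin{lemma}\label{lem:chart}
If the tuple is a $b$-frame at $y\in\cO$, then
$N^\circ y\subset\Phi(\Z_p^k,y)$.
\end{lemma}

\begin{proof}
Put $a=b+1$ and $y_t=\Phi(t,y)$, and let $y'\in N^\circ y$. Suppose that
$t\in p^a\Z^k$ and that $\rho=|y'-y_t|$ satisfies $\rho\le p^{-2b-1}$.
This holds for $t=0$. If $\rho>0$, we find another such $t$ for which the
distance is at most $\rho/p$. The lemma then follows by compactness.

We have $y'=gy_t$ for some $g\in N\cap\Gamma_a$. By
Lemma~\ref{lem:estimates}(i),
\[
y'-y_t=\xi_g(y_t)+O(\rho/p),\qquad|\xi_g(y_t)|=\rho.
\]
The tuple is still a $b$-frame at $y_t$, so its values form a basis of
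$\cD_N(y_t)$. Hence there is $\tau\in\Z^k$ with
$|\tau|\le p^b\rho\le p^{-a}$ and
\[
y'-y_t=\sum_i\tau_i\xi_{h_i}(y_t)+O(\rho/p).
\]
On the other hand,
\[
\exp((t_i+\tau_i)\xi_{h_i})-\exp(t_i\xi_{h_i})
=\tau_i\xi_{h_i}+O(p^{-a}|\tau|).
\]
Apply Lemma~\ref{lem:estimates}(ii) to these operators, and evaluate on
the coordinates at $y$. Since $|y_t-y|\le p^{-a}$, we get
\[
y_{t+\tau}-y_t=\sum_i\tau_i\xi_{h_i}(y_t)+O(p^{-a}|\tau|).
\]
As $p^{-a}|\tau|\le\rho/p$, it follows that $|y'-y_{t+\tau}|\le\rho/p$.
\end{proof}

We need to count zeros uniformly in the center of the chart. The next
lemma combines a finiteness argument of J.~Denef--L.~van den Dries
\cite{DvdD} with a bound of J.~Oesterl\'e \cite{Oesterle}. We include the
proof.

\begin{lemma}\label{lem:zeros}
Let $k\ge1$ and $F\in\Q_p\langle t_1,\ldots,t_k,w_1,\ldots,w_m\rangle$.
There is $\delta$ such that, for every $w\in\Z_p^m$ with $F(\cdot,w)\ne0$
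and every $r\ge0$, the zeros of $F(\cdot,w)$ in $\Z_p^k$ meet at most
$\delta p^{(k-1)r}$ classes modulo $p^r$.
\end{lemma}

\begin{proof}
For $0\ne\varphi\in\Q_p\langle t\rangle$, scale $\varphi$ to have norm
$1$, and let $\rdeg\varphi$ be the degree of its reduction
$\bar\varphi\in\mathbb F_p[t]$.

Write $F=\sum_\alpha a_\alpha(w)t^\alpha$, so that $\|a_\alpha\|\to0$.
The algebra $\Q_p\langle w\rangle$ is Noetherian and its ideals are closed
\cite[Section~5.2]{BGR}. By the open mapping theorem, there are a finite
set $I$ and a constant $C$ such that
\[
a_\alpha=\sum_{\beta\in I}c_{\alpha\beta}a_\beta,
\qquad\|c_{\alpha\beta}\|\le C\|a_\alpha\|.
\]
Choose $\delta$ so that $C\|a_\alpha\|<1$ for $|\alpha|>\delta$. If
$F(\cdot,w)\ne0$, then $|a_\alpha(w)|<\max_{\beta\in I}|a_\beta(w)|$ for
these $\alpha$. Thus $\rdeg F(\cdot,w)\le\delta$.

Now let $\|\varphi\|=1$ and $u\in\{0,\ldots,p-1\}^k$, and let $m_u$ be the
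multiplicity of $\bar\varphi$ at $u$. The coefficients of degree $j$ in
$\varphi(u+pt)$ have valuation at least $j$, and some coefficient of
degree $m_u$ has valuation exactly $m_u$. Hence
$\rdeg\varphi(u+pt)\le m_u$. The Schwartz--Zippel lemma with
multiplicities \cite{DKSS} states that
$\sum_um_u\le p^{k-1}\deg\bar\varphi$. Iterating, we obtain
\[
\sum_{u\in\{0,\ldots,p^r-1\}^k}\rdeg\varphi(u+p^rt)
\le p^{(k-1)r}\rdeg\varphi.
\]
Each class containing a zero contributes at least $1$ to this sum.
\end{proof}

Call a point $y\in\Gamma x$ \emph{accidental} for $(N,V)$ if $y\in V$ but
$N^\circ y\not\subset V$.

\begin{proposition}\label{prop:cover}
If $k=0$, there are no accidental points. If $k\ge1$, the accidental
points in any one $N$-orbit are covered by $\ll p^{(k-1)r}$ balls of
radius $p^{-r}$, for every $r\ge0$. The implied constant is independent of
the orbit and depends on $V$ only through the degrees of its equations.
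\end{proposition}

\begin{proof}
If $k=0$, Lemma~\ref{lem:chart} gives $N^\circ y=\{y\}$. Let $k\ge1$, and
suppose that $V$ is cut out in $X$ by forms of degree $D$. The points of
$\Gamma x$ are rational over the fraction field $K$ of $R$. Expanding the
coefficients of the forms in a basis of $\C$ over $K$, we see that
$V\cap\Gamma x$ is cut out in $\Gamma x$ by forms of degree $D$ over $K$.

An $N$-orbit is a union of at most $[N:N^\circ]$ orbits $N^\circ y$. If
one of these contains an accidental point, then one of our forms, say $P$,
does not vanish identically on it. Scale $P$ to have coefficients in
$\Z_p$, and dehomogenize it by a coordinate that is a unit on the disc of
$y$. With $\Phi$ as in Lemma~\ref{lem:chart}, the series
$t\mapsto P(\Phi(t,y))$ is nonzero, and every point of
$V\cap N^\circ y$ is the image of one of its zeros.

Apply Lemma~\ref{lem:zeros}, with $w$ consisting of $y$ and the
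coefficients of $P$. There are only finitely many discs and tuples, and
$\Phi$ is $1$-Lipschitz in $t$. This gives the required covering.
\end{proof}

\section{Escape from small balls}\label{sec:escape}

Fix integers $k,M\ge1$. We call a subgroup $H\le\Gamma$
\emph{$(k,M)$-rich} if, at every point of $\cO$, the values of the
brackets of length at least $M$ over $H\cap\Gamma_1$ span a space of
dimension at least $k$. Choosing a finite system of frames shows that
every such group has a finitely generated subgroup with the same property.

We first construct short words that separate points at a prescribed scale.
Commutators play the same role here as in the Solovay--Kitaev argument and
its $p$-adic version by A.~Gamburd--M.~Shahshahani \cite{GS}.

\begin{lemma}\label{lem:words}
Let $H$ be $(k,M)$-rich. There are a finite symmetric set
$\Sigma\subset H$ and integers $J,j_0$ with the following property. For
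each $j\ge j_0$, there are $J$ families of $p^{k(j-j_0)}$ words in
$\Sigma$, all of length $\ll p^{j/M}$, such that for every $y\in\cO$ the
words of one family send $y$ into pairwise distinct balls of radius
$p^{-j}$.
\end{lemma}

\begin{proof}
Choose a finite system of $b$-frames consisting of brackets of length at
least $M$ over $H\cap\Gamma_1$. Let $J$ be the number of tuples, and let
$\Sigma$ consist of the group elements involved and their inverses. Fix
one tuple $(\xi_1,\ldots,\xi_k)$. By Lemma~\ref{lem:estimates}(iii), there
is $s_0\ge b+1$, common to all tuples, such that for $s\ge s_0$ we have
words $c_{i,s}$ of length $\ll p^{s/M}$ with
\[
c_{i,s}^*=1+p^s\xi_i+O(p^{-s-b-1}).
\]
Put $j_0=s_0+b$. For $t=(t_1,\ldots,t_k)$ with
\[
t_i=\sum_{s_0\le s<j-b}t_{i,s}p^s,\qquad0\le t_{i,s}<p,
\]
define $w_t=\prod_{i,s}c_{i,s}^{t_{i,s}}$, with the factors in a fixed
order. There are $p^{k(j-j_0)}$ such words, each of length
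$\ll\sum_{s<j}p^{s/M}\ll p^{j/M}$.

Suppose that $|t-t'|=p^{-s}$. The digits of $t$ and $t'$ below position
$s$ agree, so Lemma~\ref{lem:estimates}(ii) gives
\[
w_t^*-w_{t'}^*=\sum_i(t_i-t_i')\xi_i+O(p^{-s-b-1}).
\]
If the tuple is a $b$-frame at $y$, it follows that
$|w_ty-w_{t'}y|\ge p^{-s-b}>p^{-j}$.
\end{proof}

These words yield a Nash inequality by the averaging argument of
T.~Coulhon--L.~Saloff-Coste \cite{CSC}; see also \cite{DSC}. We allow
arbitrary elements of $\Gamma$ between the random steps.

\begin{proposition}\label{prop:balls}
Let $\nu$ be a probability measure on $\Gamma$ with finite support $T$.
Suppose that $\langle T^{-1}T\rangle$ and $\langle TT^{-1}\rangle$ are
both $(k,M)$-rich. There is $C$ with the following property. If $r\ge0$
and $m\ge Cp^{2r/M}$, if $\sigma_1,\ldots,\sigma_m$ are independent with
law $\nu$, and if $h_0,\ldots,h_m\in\Gamma$, then
\[
\Prob(h_m\sigma_mh_{m-1}\cdots h_1\sigma_1h_0x\in B)\le Cp^{-kr}
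\]
for every ball $B$ of radius $p^{-r}$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:words} to $H=\langle T^{-1}T\rangle$. Bounded values
of $r$ are covered by enlarging $C$, so assume $r\ge j_0$. Let $\cO_r$ be
the finite set of balls of radius $p^{-r}$ meeting $\cO$. The group
$\Gamma$ permutes it. Let $\varphi$ be a probability distribution on
$\cO_r$, and put
\[
\varphi'=\mathbb E(\varphi\circ\sigma^{-1}),\qquad
\mathcal E(\varphi)=\|\varphi\|_2^2-\|\varphi'\|_2^2,
\]
where $\sigma$ has law $\nu$ and the norms refer to counting measure. For
an independent copy $\sigma'$ of $\sigma$,
\[
\mathcal E(\varphi)
=\tfrac12\,\mathbb E\|\varphi\circ\sigma^{-1}\sigma'-\varphi\|_2^2 .
\]
Each element of $\Sigma$ is a fixed product of elements of $T^{-1}T$. By
the triangle inequality, a word $w$ of length $\ell$ in $\Sigma$ therefore
satisfies
\begin{equation}\label{eq:path}
\|\varphi\circ w-\varphi\|_2^2\ll\ell^2\mathcal E(\varphi).
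\end{equation}

Fix $j_0\le j\le r$ and put $\varepsilon_j=p^{-k(j-j_0)}$. For each
$B'\in\cO_r$, choose a point of $B'\cap\cO$ and the family provided by
Lemma~\ref{lem:words} at that point. Let $\psi(B')$ be the average of
$\varphi(wB')$ over this family. The balls $wB'$ are distinct, so
$\psi\le\varepsilon_j$. Since there are only $J$ families,
\eqref{eq:path} gives
$\|\varphi-\psi\|_2^2\ll p^{2j/M}\mathcal E(\varphi)$. Moreover,
\[
\|\varphi\|_2^2
=\langle\varphi,\varphi-\psi\rangle+\langle\varphi,\psi\rangle
\le\tfrac12\|\varphi\|_2^2+\tfrac12\|\varphi-\psi\|_2^2+\varepsilon_j .
\]
Thus there is $0<c<1$, independent of $j$ and $r$, such that
\begin{equation}\label{eq:nash}
\|\varphi'\|_2^2-2\varepsilon_j
\le(1-cp^{-2j/M})\bigl(\|\varphi\|_2^2-2\varepsilon_j\bigr).
\end{equation}

The random steps do not increase the norm, and the $h_i$ preserve it.
Initially the squared norm is at most $1=\varepsilon_{j_0}$. By
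\eqref{eq:nash}, it passes from at most
$3\varepsilon_{j-1}=3p^k\varepsilon_j$ to at most $3\varepsilon_j$ within
$\ll p^{2j/M}$ steps. Summing over $j\le r$, we find that it is
$\ll p^{-kr}$ after $C'p^{2r/M}$ steps, for a constant $C'$.

The same conclusion holds for the steps $\sigma_i^{-1}$, because
$\langle TT^{-1}\rangle$ is rich. Write the whole product as $vu$, where
$u$ and $v$ are independent and each contains at least
$\lfloor m/2\rfloor$ random steps. Then
\[
\Prob(vux\in B)=\sum_{B'\in\cO_r}\Prob(ux\in B')\,\Prob(v^{-1}B=B')
\ll p^{-kr}
\]
by the Cauchy--Schwarz inequality.
\end{proof}

\begin{corollary}\label{cor:accidental}
Let $N$ be as in Section~\ref{sec:orbits}, with $k=k(N)\ge1$, and let
$\nu$ be as in Proposition~\ref{prop:balls}. Let $E$ be the set of
accidental points for $(N,V)$ in one $N$-orbit. Then
\[
\Prob(h_m\sigma_m\cdots\sigma_1h_0x\in E)\ll m^{-M/2},
\]
uniformly in the orbit and in the $h_i$.
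\end{corollary}

\begin{proof}
We may assume that $m\ge C$. Take the largest $r$ with $Cp^{2r/M}\le m$.
By Propositions~\ref{prop:cover} and~\ref{prop:balls}, the probability is
$\ll p^{(k-1)r}p^{-kr}=p^{-r}\ll m^{-M/2}$.
\end{proof}

\section{Counting returns to a subvariety}\label{sec:returns}

We apply Corollary~\ref{cor:accidental} to two different normal subgroups.
The first comes from the derived series.

\begin{lemma}\label{lem:derived}
Let $N_0\le\Gamma_1$ be normal in $\Gamma$. Some term $N$ of its derived
series either has $k(N)=0$ or is $(k(N),M)$-rich for every $M$.
\end{lemma}

\begin{proof}
The terms of the derived series are normal in $\Gamma$, and their
dimensions $k(\cdot)$ do not increase. Choose a term $N$ at which the
minimum is attained. Then $k(N^{(j)})=k(N)$ for all $j$.

Let $\mathfrak n_M$ be the closed $\Q_p$-span, in the operator norm, of
the brackets of length at least $M$ over $N$. The Jacobi identity gives
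$[\mathfrak n_M,\mathfrak n_{M'}]\subset\mathfrak n_{M+M'}$. Suppose that
$H\le N$ and $\xi_h\in\mathfrak n_M$ for all $h\in H$. The
Campbell--Hausdorff series converges for operators of norm at most $1/p$
\cite[Chapter~6]{DDMS}. It shows that $h\mapsto\xi_h$ induces a
homomorphism from $H$ to the additive group
$\mathfrak n_M/\mathfrak n_{2M}$. Hence $\xi_h\in\mathfrak n_{2M}$ for all
$h\in[H,H]$.

By induction, $\xi_h\in\mathfrak n_{2^j}$ for all $h\in N^{(j)}$.
Subspaces of $\Q_p^d$ are closed, so the values at $y\in\cO$ of the
brackets of length at least $2^j$ span a space containing
$\cD_{N^{(j)}}(y)$. The latter has dimension $k(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:derived} to $N_0=\Gamma_1\cap\Gamma'$, with $\Gamma'$
as in Lemma~\ref{lem:admissible}, and put $\Delta=N^\circ$. The group
$\Gamma/N$ is virtually solvable. Since $\Delta=N\cap\Gamma_{2b+1}$, the
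group $\Gamma/\Delta$ embeds in $\Gamma/N\times\Gamma/\Gamma_{2b+1}$, so
it is virtually solvable too. The event in the theorem says that $x_n$ is
accidental for $(N,V)$. By Proposition~\ref{prop:cover}, we may assume
that $k=k(N)\ge1$.

Fix $M\ge2A$. Choose a finite symmetric set $T\subset N$ that contains $1$
and generates a $(k,M)$-rich group. Let $\nu$ be the uniform measure on
$T$. By Lemma~\ref{lem:admissible}, there are $L\ge1$, $0<\eta<1$, and a
probability measure $\nu'$ such that
\[
\mu^{*L}=\eta\nu+(1-\eta)\nu'.
\]
Split $g_n$ into $\lfloor n/L\rfloor$ blocks of length $L$ and a
remainder. Sample each block from $\nu$ with probability $\eta$ and from
$\nu'$ otherwise. Outside an event of exponentially small probability,
the number $m$ of blocks sampled from $\nu$ is at least $\eta n/(2L)$.

Condition on the positions of these blocks and on all the other factors.
Then
\[
g_n=h_m\sigma_mh_{m-1}\cdots h_1\sigma_1h_0,
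\]
where the $h_i$ are fixed and the $\sigma_i$ are independent with law
$\nu$. Since $N$ is normal and contains the $\sigma_i$, the point $x_n$
lies in the fixed orbit $Nh_m\cdots h_0x$. By
Corollary~\ref{cor:accidental}, it is accidental with conditional
probability $\ll m^{-M/2}\ll n^{-A}$.

This proves the estimate. The almost sure statement follows from the case
$A=2$ and the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Let $Z$ be the Zariski closure of $\Delta x$. We claim that $Z=X$.

An infinite finitely generated virtually solvable group has a subgroup of
finite index that maps onto $\Z$. In case~(i), $\Gamma/\Delta$ is
therefore finite. Then $X$ is a finite union of translates of $Z$, and
$Z=X$ by irreducibility.

In case~(ii), the free subgroup contains an element $f\ne1$ of $\Delta$.
Suppose that $Z\ne X$, and let $q$ be the number of its components. Each
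translate $gZ$ is $\Delta$-invariant, so $f^{q!}$ preserves each component
of each $gZ$. These components cover $\Gamma x$. If only finitely many of
them are curves, then $f^{q!}$ fixes a dense set of points and is the
identity, which is impossible. Otherwise $f^{q!}$ has infinitely many
invariant curves. A birational map of a surface with this property
preserves a rational fibration \cite{Cantat}, contrary to the hypothesis.
This proves the claim.

Every set $\Delta x_n=g_n\Delta x$ is now Zariski dense. For $V\ne X$,
Theorem~\ref{thm:main} gives the estimate and shows that almost surely
$x_n\in V$ only finitely often. As in the proof of
Proposition~\ref{prop:cover}, the set $V\cap\Gamma x$ is cut out by
finitely many forms over the countable field $K$. There are only countably
many such sets, so almost surely the conclusion holds for all $V\ne X$ at
once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
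Let $S=\supp\mu$, fix $f\in S$, and let $\Lambda$ be the normal closure of
$S^{-1}S$ in $\Gamma$. Then $g_n\in\Lambda f^n$. Put
$N=\Lambda\cap\Gamma_1$ and $k=k(N)$. We first show that
\begin{equation}\label{eq:half}
\Prob\bigl(x_n\text{ is accidental for }(N,V)\bigr)\ll n^{-1/2}.
\end{equation}
Again we may assume that $k\ge1$.

The groups $H_L=\langle(S^L)^{-1}S^L\rangle$ increase with $L$. Their
union $H\le\Lambda$ satisfies $s^{-1}Hs\subset H$ for all $s\in S$. Its
image in any finite quotient of $\Gamma$ is therefore normal and equal to
the image of $\Lambda$. Thus, for $g\in N$ and $a\ge1$, there is
$h\in H\cap\Gamma_1$ with $h^*=g^*+O(p^{-a})$, and hence
$\xi_h=\xi_g+O(p^{-a})$. Approximating a finite system of frames for $N$
in this way, we see that $H_L$ is $(k,1)$-rich for all large $L$. The same
argument applies to $S^{-1}$, since $\Lambda$ is also the normal closure
of $SS^{-1}$.

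Consequently, $\nu=\mu^{*L}$ satisfies the hypothesis of
Proposition~\ref{prop:balls} with $M=1$ for some $L$. The point $x_n$ lies
in $\Lambda f^nx$, which is a union of at most $[\Lambda:N]$ orbits of
$N$. Condition on the first $n-L\lfloor n/L\rfloor$ steps and apply
Corollary~\ref{cor:accidental}. This proves \eqref{eq:half}.

It remains to study the event $N^\circ x_n\subset V$. For a coset $c$ in
the finite group $\Lambda/N^\circ$, define the subvariety
$V_c=\bigcap_{g\in c}g^{-1}V$. Then
\begin{equation}\label{eq:mainterm}
\Prob(N^\circ x_n\subset V)
=\sum_{c\in\Lambda/N^\circ}\Prob(g_nf^{-n}\in c)\,\mathbf 1_{V_c}(f^nx).
\end{equation}
Each indicator is eventually periodic in $n$, by the dynamical
Mordell--Lang theorem for the single automorphism $f$ \cite{BGT}. Since
$N^\circ=\Lambda\cap\Gamma_{2b+1}$, the coset of $g_nf^{-n}$ is determined
by the images of $g_n$ and $f^n$ in the finite group
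$\Gamma/\Gamma_{2b+1}$. The law of a finite Markov chain is periodic up to
an exponentially small error. Hence so is \eqref{eq:mainterm}. Together
with \eqref{eq:half}, this proves the first assertion.

If $\mu$ is admissible, the identity is a nonempty positive word in $S$,
so the cyclic group $\Gamma/\Lambda$ is finite. Then $N^\circ$ has finite
index in $\Gamma$. Under the remaining hypotheses, $N^\circ x_n$ is Zariski
dense and \eqref{eq:mainterm} vanishes.
\end{proof}

\section{Groups with property (T)}\label{sec:kazhdan}

We pass from stabilizers to subvarieties by a Cauchy--Schwarz induction.
X.~H.~Han--B.~Yang \cite[Proposition~4.3]{HY} use such an induction for
polynomials of bounded degree on a linear group; see also \cite{BB}. Here
degrees grow along the walk, so at each stage we duplicate only a small
proportion of the steps.

\begin{proof}[Proof of Theorem~\ref{thm:kazhdan}]
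Let $Z\ne X$ be an irreducible subvariety meeting $\Gamma x$. Its orbit
$\Gamma Z$ is infinite, since its translates cover the dense set
$\Gamma x$. The subgroup $\Gamma'$ of Lemma~\ref{lem:admissible} has
property~(T) and has no nonzero invariant vector in $\ell^2(\Gamma Z)$.
Choose $L$ so that $\supp\mu^{*L}$ contains $1$ and a Kazhdan set for
$\Gamma'$. For independent $\sigma,\sigma'$ with law $\mu^{*L}$,
\[
\|v\|^2-\|\mathbb E\,\sigma v\|^2
=\tfrac12\,\mathbb E\|\sigma v-\sigma'v\|^2\gg\|v\|^2,
\qquad v\in\ell^2(\Gamma Z),
\]
uniformly in $Z$. So there is $\rho<1$, independent of $Z$, such that
\begin{equation}\label{eq:gap}
\Prob(g_mZ'=Z'')\ll\rho^m\qquad\text{for all }Z',Z''\in\Gamma Z.
\end{equation}

The inverse of each element of $\supp\mu$ is given by forms of bounded
degree on the members of a finite open cover of $X$. By B\'ezout's
inequality, there is $\lambda\ge1$ such that
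\begin{equation}\label{eq:degree}
\deg(g^{-1}Z)\le\lambda^m\deg Z\qquad\text{for }g\in\supp\mu^{*m}.
\end{equation}

We show by induction on $j<\dim X$ that there are $C_j,c_j>0$ with
\[
\Prob(x_n\in Z)\le C_j\deg(Z)\,e^{-c_jn}
\]
for all subvarieties $Z$ of dimension at most $j$. It suffices to treat
irreducible $Z$ meeting $\Gamma x$. The case $j=0$ is \eqref{eq:gap}.

For $j\ge1$, write $x_n=\sigma x_{n-m}$, where $\sigma$ has law $\mu^{*m}$
and is independent of $x_{n-m}$. Let $\sigma'$ be a further independent
copy of $\sigma$. Conditioning on $x_{n-m}$, we obtain
\[
\Prob(x_n\in Z)^2
\le\Prob\bigl(x_{n-m}\in\sigma^{-1}Z\cap\sigma'^{-1}Z\bigr).
\]
By \eqref{eq:gap}, the two translates coincide with probability
$\ll\rho^m$. When they differ, their intersection has dimension at most
$j-1$, and by \eqref{eq:degree} its degree is at most
$\lambda^{2m}(\deg Z)^2$. The induction hypothesis gives
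\[
\Prob(x_n\in Z)^2\ll\rho^m+\lambda^{2m}(\deg Z)^2e^{-c_{j-1}(n-m)}.
\]
Take $m=\lfloor\varepsilon n\rfloor$, where $\varepsilon>0$ satisfies
$\varepsilon(2\log\lambda+c_{j-1})\le c_{j-1}/2$. Both terms then decay
exponentially in $n$, and taking square roots completes the induction.
\end{proof}

\paragraph{\textbf{Further directions}.}
We do not know whether the rate in Theorem~\ref{thm:main} is always
exponential. Taking $V=\{x\}$ and applying Kesten's criterion, such a rate
would show that an amenable group $\Gamma$ acts on each orbit through a
virtually solvable quotient. Our method also leaves open the case of
ramified endomorphisms, which need not act isometrically on residue discs.

\end{document}
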